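\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\ze}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Rational Hall Conductance from a Spectral Gap]{Rational Hall Conductance\\ from a Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
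We study charge-conserving systems of interacting fermions or spins on the infinite square lattice, with interactions decaying faster than any power. We prove that the Hall conductance of every locally unique gapped ground state is a rational multiple of $e^2/h$. The denominator is bounded in terms of the gap, the size and decay of the interactions, and the number of orbitals per site. No assumption is made on the degeneracy on a torus, on the number of anyon types, or on Haag duality. The proof compares the entropy produced by inserting many flux quanta with an upper bound which we derive from the gap alone.
\end{abstract}

\maketitle

\section{Introduction}

In units of $e^2/h$, the Hall conductance of a two-dimensional insulator is observed to be an integer \cite{KDP} or a fraction \cite{TSG}. Without interactions, the integer is a Chern number \cite{TKNN}. For interacting particles on a torus with a $q$-fold ground state, Niu, Thouless and Wu \cite{NTW} obtained a fraction $p/q$ after averaging over the boundary conditions. Hastings and Michalakis \cite{HM} removed the averaging for a unique ground state. Koma \cite{Koma} treated a $q$-fold ground state without averaging, assuming that no further infinite-volume ground states arise from other boundary conditions. Bachmann, Bols, De Roeck and Fraas \cite{BBDF} proved fractional quantization without this assumption. In all of these results the denominator is an input, since the degeneracy is assumed to stay bounded as the torus grows.

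On the infinite plane there is no degeneracy to count, and other finiteness assumptions have taken its place. Kapustin and Sopenko \cite{KS} proved integrality for invertible states. Bachmann, Corbelli, Fraas and Ogata \cite{BCFO} proved rationality assuming approximate Haag duality and finitely many superselection sectors. Very recently, Drouot \cite{Drouot} proved it assuming that the state has finitely many anyon types. These works leave open whether a gapped ground state can have an irrational Hall conductance.

In the present paper, we show that it cannot. The idea is as follows. Inserting $j$ flux quanta through the hole of an annulus moves a charge $2\pi j\sigma_{12}$ into the hole \cite{Laughlin}, and this charge can be measured modulo one within the annulus. If $2\pi\sigma_{12}$ is irrational, one obtains many states which look alike locally but can be distinguished on the annulus. As in the lower bounds on topological entanglement entropy \cite{KLLRS,Levin}, this forces a certain combination of ground-state entropies to be large. We prove that at the length scale $\ell$ this combination grows more slowly than any power of $\log\ell$, which gives a contradiction.

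Our upper bound owes much to OpenAI's recent proof of the two-dimensional area law \cite{OAI}. That theorem does not apply here: it requires a unique gapped ground state on a finite planar domain, whereas a Hall sample is expected to have gapless edges. We follow its plan, which passes from a subvolume law to a bound on the mutual information across a collar, amplifies that bound, and ends with entropy chain rules. The arguments taken from \cite{OAI} are identified where they occur and are proved in the form needed here. Its central part, an analysis on symmetric tensor powers, is replaced by a new factorization of the imaginary-time evolution (Proposition~\ref{prop:fact}). We also reduce the width of the collar to an arbitrarily small power of its diameter, which is essential for the application.

The paper is arranged as follows. Section~\ref{sec:model} describes the model and states the main Theorem~\ref{thm:main}. The Hall conductance is defined in Sec.~\ref{sec:LR}. Section~\ref{sec:entropy} states the entropy bound, Theorem~\ref{thm:entropy}. We construct the states with inserted fluxes in Sec.~\ref{sec:flux} and prove Theorem~\ref{thm:main} in Sec.~\ref{sec:proof}. The longer proof of Theorem~\ref{thm:entropy} occupies Appendices~\ref{app:entropy} and \ref{app:fact}.

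\section{Lattice Fermions on the Plane}
\label{sec:model}

Let $\cA$ be the algebra of fermions on $\ze^2$ with $d$ orbitals per site. We write $\cA_X$ for the subalgebra of a region $X$, and $\EE_X$ for the trace-preserving conditional expectation onto it. Distances are taken in the maximum norm, $\cB_r(x)$ is the ball of radius $r$, and $X^{+r}$ is the $r$-neighborhood of $X$. The \emph{size} of a rectangle is the number of sites on its longer side. The number operator at $x$ is $n_x$, and $N_\Gamma:=\sum_{x\in\Gamma}n_x$. An observable is \emph{neutral} if it is invariant under the gauge transformations generated by $N_{\ze^2}$.

A family $\{h_x\}_{x\in\ze^2}$ is \emph{almost local} if
\begin{equation}
\label{almostlocal}
\|h_x\|\le F(0),\qquad \|h_x-\EE_{\cB_r(x)}h_x\|\le F(r)
\end{equation}
for a function $F(r)=O(r^{-\infty})$, that is, one decaying faster than any power. The Hamiltonian is the formal sum $H=\sum_xh_x$ of an almost local family of neutral self-adjoint operators. This includes bounded hopping amplitudes and interactions of finite range in an arbitrary magnetic field. Translation invariance is not required.

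\begin{defn}
\label{def:gap}
A gauge-invariant state $\omega$ is a \emph{locally unique ground state with gap} $\gamma>0$ if
\begin{equation}
\label{gap}
\omega(O^*[H,O])\ge\gamma\bigl(\omega(O^*O)-|\omega(O)|^2\bigr)
\end{equation}
for every neutral local observable $O$.
\end{defn}

The gap condition of \cite{KS,BCFO,Drouot} requires (\ref{gap}) for all local $O$, and gauge invariance then follows \cite{KS}. We ask only for a gap at fixed particle number, as in \cite{Koma}.

\begin{thm}
\label{thm:main}
For every $d$, $F$ and $\gamma$ there is a finite $q_0$ with the following property. If $\omega$ is a locally unique ground state of $H$ with gap $\gamma$, then its Hall conductance is
\begin{equation}
\label{main}
\sigma_{12}=\frac1{2\pi}\frac pq
\end{equation}
with integers $p$ and $1\le q\le q_0$.
\end{thm}

The conductance is defined by (\ref{sigma}) below, in units where $e^2/h=1/2\pi$. For the periodic systems of \cite{Koma} we obtain the following.

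\begin{cor}
\label{cor:torus}
Let $H$ have finite range, and let $H^{(\Lambda)}$ be periodic versions of it on tori $\Lambda\nearrow\ze^2$. In a sector of fixed particle number, let $P_\Lambda$ project onto the $q_\Lambda$ lowest eigenvectors, where $q_\Lambda$ may grow arbitrarily. Assume that the splitting of these levels tends to zero and that the gap above them is at least $\gamma$. Put $\omega_\Lambda=q_\Lambda^{-1}\Tr(P_\Lambda\,\cdot\,)$, and assume that $\|P_\Lambda OP_\Lambda-\omega_\Lambda(O)P_\Lambda\|\to0$ for each local $O$. Then every limit point of $\omega_\Lambda$ satisfies {\rm(\ref{main})} with $q\le q_0$.
\end{cor}

\begin{rem}
Theorem~\ref{thm:main} also holds for spin systems with on-site dimension at most $2^d$ and integer-valued on-site charges $n_x$ of norm at most $d$. In the proof one replaces Majorana monomials by products of on-site Weyl unitaries and omits all references to parity. Thus the finiteness assumptions of \cite{BCFO,Drouot} are not needed for rationality. We do not prove that those assumptions hold, nor do we relate $q$ to a degeneracy. Our constant $q_0$ is very large.
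\end{rem}

\begin{rem}
Local uniqueness cannot simply be dropped. Let $P$ be the Fermi projection of a band insulator with Chern number one, and let $H$ be the second quantization of $1-P$. For $0<s<1$, the quasi-free state with one-particle density matrix $sP$ is a ground state whose excitation spectrum lies in $\{0,1,2,\ldots\}$. The commutator in (\ref{sigma}) is quadratic in the fermions. Hence the conductance is $s$ times that of the filled band, and it can be irrational.
\end{rem}

Throughout, constants $C,c>0$, thresholds for ``large'', and $O(\cdot)$ estimates depend only on $d,F,\gamma$ and on exponents fixed in the context.

\section{Linear Response}
\label{sec:LR}

We use the Lieb--Robinson bound \cite{LiebRobinson,NSY} in two standard forms. First, let $k_y$ be uniformly bounded self-adjoint operators with $[k_y,k_{y'}]=0$ for $|y-y'|>2b$. Suppose that $O$ commutes with all $k_y$ with $|y-x|\le R$, and let $O(t)$ be its evolution under the sum of any subfamily. Then
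\begin{equation}
\label{LR0}
\|[k_x,O(t)]\|\le C\|O\|e^{-R/2b}\quad\text{for }|t|\le cR/b^3 .
\end{equation}
Second, for the evolution generated by an even almost local family, and for even $O\in\cA_X$ with $|X|\le r^3$,
\begin{equation}
\label{LR}
\|O(t)-\EE_{X^{+r}}O(t)\|=\|O\|\,O(r^{-\infty})\quad\text{for }|t|\le r^{1/10}.
\end{equation}
The latter follows from the finite-range bound by truncating the terms at range $r^{1/4}$; see also \cite{TW}.

Let $\tau_t$ be the dynamics of $H$. Adding a constant to $O$ in (\ref{gap}) shows that $\omega$ is stationary. Let $\Omega$ be its GNS vector and $\hat H$ the generator with $\hat H\Omega=0$. Then (\ref{gap}) says that $\hat H\ge\gamma(1-|\Omega\rangle\langle\Omega|)$ on the subspace generated by neutral observables. Choose a real, odd, bounded function $W(t)=O(|t|^{-\infty})$ with $\int W(t)e^{itE}dt=-i/E$ for $|E|\ge\gamma$, as in \cite{BBDF,KS}. Put $\mathcal I(O):=\int W(t)\tau_t(O)\,dt$. By (\ref{LR}), $\mathcal I$ preserves almost locality. For neutral $O$,
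\begin{equation}
\label{inverse}
\mathcal I(O)\Omega=-i\hat H^{-1}\bigl(O-\omega(O)\bigr)\Omega .
\end{equation}

For $\Gamma\subset\ze^2$ we define the neutral almost local families
\[
J_x^\Gamma:=i[h_x,N_\Gamma],\qquad K_x^\Gamma:=\mathcal I(J_x^\Gamma).
\]
If $\Gamma$ and $\Gamma'$ agree in $\cB_r(x)$, then $\|K_x^\Gamma-K_x^{\Gamma'}\|=O(r^{-\infty})$. In particular, $K_x^\Gamma$ decays rapidly away from the boundary of $\Gamma$. For finite $\Gamma$ we write $J^\Gamma$ and $K^\Gamma$ for the sums over $x$. Since $J^\Gamma\Omega=i\hat HN_\Gamma\Omega$, the dressed charge $\bar N_\Gamma:=N_\Gamma-K^\Gamma$ satisfies
\begin{equation}
\label{dressed}
\bar N_\Gamma\Omega=\omega(N_\Gamma)\Omega .
\end{equation}

Let $\Gamma_j=\{x:x^{(j)}\ge0\}$ for $j=1,2$. Following \cite{Koma}, one switches on a potential in the box $\Gamma(\mathcal M)=[-\mathcal M,\mathcal M]\times[0,2\mathcal M]$ and measures the current $J_{\mathcal N}=\sum_{|x|\le\mathcal N}J_x^{\Gamma_1}$. The response coefficient is
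\begin{equation}
\label{sigma}
\sigma_{12}:=\lim_{\mathcal N\to\infty}\lim_{\mathcal M\to\infty}\lim_{\eta\downarrow0}\;
i\int_{-\infty}^0ds\,se^{\eta s}\,\omega\bigl([J_{\mathcal N},\tau_s(J^{\Gamma(\mathcal M)})]\bigr).
\end{equation}
In the spectral representation the zero-energy terms cancel, and $\int_{-\infty}^0se^{(\eta\pm iE)s}ds\to E^{-2}$. By (\ref{inverse}), the innermost limit is $i\omega([\mathcal I(J_{\mathcal N}),K^{\Gamma(\mathcal M)}])$. Therefore
\begin{equation}
\label{kubo}
\sigma_{12}=i\sum_{x,y}\omega\bigl([K_x^{\Gamma_1},K_y^{\Gamma_2}]\bigr),
\end{equation}
and the summands decay rapidly in $|x|+|y|$. The manner in which $J_{\mathcal N}$ is cut off at its ends is thus immaterial. Formula (\ref{kubo}) is the one used in \cite{BCFO}.

\section{An Entropy Bound}
\label{sec:entropy}

We write $S(A)$ for the von Neumann entropy of $\omega$ on a finite region $A$. For disjoint regions, $AB$ is their union, $S(A|B)=S(AB)-S(B)$ and $I(A:B)=S(A)-S(A|B)$.

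Order the modes so that each of several disjoint regions forms a block. The Jordan--Wigner map sends an even operator on consecutive blocks to an operator on the corresponding tensor factors. For an even state it therefore preserves the entropy of consecutive blocks. Hence strong subadditivity and weak monotonicity \cite{LiebRuskai} hold in their usual form. They say that
\[
\Sigma(A;B,B'):=S(A|B)+S(A|B')
\]
decreases when $B$ or $B'$ is enlarged, and is nonnegative. Here $A,B,B'$ are disjoint. If $A$ is divided into ordered pieces $A_i$, the chain rule gives
\begin{equation}
\label{chain}
\Sigma(A;B,B')=\sum_i\Sigma(A_i;BA_{<i},B'A_{>i}).
\end{equation}
We also use continuity of the entropy \cite{Winter}: changing a state by $\epsilon$ in trace norm changes $S(A)$ and $S(A|B)$ by at most $C|A|\sqrt\epsilon$.

Two special cases will be needed. The first is
\[
\mu(X,m):=\Sigma(X;\emptyset,X^{+m}\setminus X).
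\]
By weak monotonicity, $I(X:Y)\le\mu(X,m)$ for every finite $Y$ outside $X^{+m}$. For the second, let $A$ be a square of side $\ell$, and distribute the eight surrounding squares of side $\ell$ between $B$ and $B'$. We denote by $\delta(\ell)$ the supremum of $\Sigma(A;B,B')$ over all such configurations.

\begin{thm}
\label{thm:entropy}
Under the assumptions of Theorem~\ref{thm:main}, the following hold.
\begin{enumerate}
\item[(a)] For every $\alpha>0$, $\mu(X,n^\alpha)=O(n^{-\infty})$ uniformly over rectangles $X$ of size at most $n$.
\item[(b)] For every $p>0$, $\delta(\ell)\le C(\log\ell)^p$ for $\ell=2,4,8,\ldots$.
\end{enumerate}
\end{thm}

The proof is given in Appendix~\ref{app:entropy}.

\section{Inserting the Fluxes}
\label{sec:flux}

The string operators below are those of \cite{BBDFanyon,KS}. We need them for a number of flux quanta which grows with the length scale.

Let $\ell$ be a large power of two, and put $Q_\ell:=\lceil\exp\sqrt{\log\ell}\,\rceil$. Define
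\begin{gather*}
D=[0,20\ell)\times[-10\ell,10\ell),\qquad E=[-10\ell,10\ell)\times[0,20\ell),\\
A=[-\ell/2,\ell/2)^2,\qquad G=E^{+\ell/2}\cap(E^c)^{+\ell/2}.
\end{gather*}
The boundaries of $D$ and $E$ cross at the origin and at $z=(10\ell,10\ell)$. The set $G$ is an annulus of width $\ell$ along the boundary of $E$, and it contains $A$. We write $K_0^\Gamma=\sum_{|x|\le6\ell}K_x^\Gamma$ and
\[
V_\phi:=e^{i\phi(N_D-K_0^D)},\qquad \bar V_\phi:=e^{i\phi\bar N_D},\qquad \psi_j:=V_{2\pi j}\Omega .
\]
In this section, $\simeq$ denotes equality up to $O(\ell^{-\infty})$ in norm, uniformly in $0\le\phi\le2\pi Q_\ell$. An operator is \emph{located} in $X$ if it is $\simeq$ an element of $\cA_X$. All norms are polynomially bounded in $\ell$, and (\ref{LR}) applies because $Q_\ell=\ell^{o(1)}$.

\begin{lem}
\label{lem:flux}
For $0\le j<Q_\ell$, let $\omega_j$ be the state given by $\psi_j$. Then $\omega_j\simeq\omega$ on $\cA_{G\setminus A}$ and on $\cA_{\cB_{2\ell}(0)}$. Moreover,
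\begin{equation}
\label{charge}
\bar N_E\psi_j\simeq\bigl(\omega(N_E)+2\pi j\sigma_{12}\bigr)\psi_j .
\end{equation}
\end{lem}

\begin{proof}
The operator $K_0^D$ is located in the $\ell/4$-neighborhood $Y$ of the segment $\{0\}\times[-6\ell,6\ell]$. Since $N_{D\setminus Y}$ has integer spectrum, $V_{2\pi j}$ is located in $Y$ as well. This set does not meet $G\setminus A$, which proves the first claim. By Duhamel's formula and (\ref{LR}), for even $O$,
\begin{equation}
\label{compare}
V_\phi^*OV_\phi\simeq
\begin{cases}
\bar V_\phi^*O\bar V_\phi&\text{if $O$ is located in }\cB_{2\ell}(0),\\
e^{-i\phi N_D}Oe^{i\phi N_D}&\text{if $O$ is located in }\cB_{2\ell}(z).
\end{cases}
\end{equation}
The first line and (\ref{dressed}) give the second claim.

The commutators $[N_E,K_x^D]$, $[K_x^E,N_D]$ and $[K_x^E,K_y^D]$ are negligible unless $x$ and $y$ are near the same crossing point. Their contribution at the origin is
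\[
Z:=-i[N_E,K_0^D]-i[K_0^E,N_D]+i[K_0^E,K_0^D],
\]
which is located in $\cB_\ell(0)$. With $K_1^E=\sum_{|x-z|\le\ell}K_x^E$ we thus have
\[
i[\bar N_E,N_D-K_0^D]\simeq Z-i[K_1^E,N_D],\qquad i[\bar N_E,\bar N_D]\simeq Z+Z',
\]
where $Z'$ is located in $\cB_\ell(z)$. Conjugate the first relation by $V_\phi$ and integrate over $\phi$. By (\ref{compare}), its last term becomes the derivative of a $2\pi$-periodic function and drops out. Hence
\begin{equation}
\label{transport}
V_{2\pi j}^*\bar N_EV_{2\pi j}\simeq\bar N_E+\int_0^{2\pi j}\bar V_\phi^*Z\bar V_\phi\,d\phi .
\end{equation}
The second relation and (\ref{dressed}) give $(Z+Z')\Omega\simeq0$. Therefore
\[
\omega(Z^2)-\omega(Z)^2\simeq\omega(Z)\omega(Z')-\omega(ZZ')\simeq0,
\]
where the last step uses Theorem~\ref{thm:entropy}(a) and Pinsker's inequality. Thus $Z\Omega\simeq\omega(Z)\Omega$.

Finally, (\ref{dressed}) implies $\omega([N_\Gamma,O])=\omega([K^\Gamma,O])$. Applying this to the first two terms of $Z$ yields $\omega(Z)\simeq i\omega([K_0^D,K_0^E])$. This is $\simeq\sigma_{12}$ by (\ref{kubo}), because $D$ and $E$ agree with $\Gamma_1$ and $\Gamma_2$ in $\cB_{9\ell}(0)$. Applying (\ref{transport}) to $\Omega$ gives (\ref{charge}).
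\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

Put $\nu=2\pi\sigma_{12}$. We claim that for each large power of two $\ell$ there are integers $p_\ell,q_\ell$ with
\begin{equation}
\label{dioph}
1\le q_\ell<Q_\ell,\qquad |q_\ell\nu-p_\ell|\le1/\ell .
\end{equation}
Suppose not. Then the phases $e^{2\pi ij\nu}$, $0\le j<Q_\ell$, are at mutual distance at least $1/\ell$. The unitary $U=\exp[2\pi i(N_E-\EE_GK^E)]$ belongs to $\cA_G$, and (\ref{charge}) gives
\[
U\psi_j\simeq e^{2\pi i(\omega(N_E)+j\nu)}\psi_j .
\]
A measurement of $U$ therefore determines $j$ with error probability $O(\ell^{-\infty})$.

Let $S_j$ be the entropy in $\omega_j$, and $\bar S$ the entropy in the uniform mixture of these states. Put $\chi(X)=\bar S(X)-Q_\ell^{-1}\sum_jS_j(X)$. The inequalities of Holevo and Fano give $\chi(G)\ge\log Q_\ell-o(1)$, while Lemma~\ref{lem:flux} gives $\chi(G\setminus A)=o(1)$.

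Let $B$ consist of the squares to the left and right of $A$, and $B'$ of the six other surrounding squares. Then $B\subset G\setminus A$, and $B'$ is disjoint from $G$. By strong subadditivity and weak monotonicity,
\begin{align*}
\chi(G)-\chi(G\setminus A)&=\bar S(A|G\setminus A)-\frac1{Q_\ell}\sum_jS_j(A|G\setminus A)\\
&\le\bar S(A|B)+\frac1{Q_\ell}\sum_jS_j(A|B').
\end{align*}
All regions on the right lie in $\cB_{2\ell}(0)$. By Lemma~\ref{lem:flux}, the right-hand side equals $\Sigma(A;B,B')+o(1)$. Thus $\sqrt{\log\ell}\le\delta(\ell)+o(1)$, contradicting Theorem~\ref{thm:entropy}(b) with $p=1/4$. This proves (\ref{dioph}).

Consequently, there is a power of two $\ell_0$, depending only on $d,F,\gamma$, such that
\[
\Bigl|\frac{p_\ell}{q_\ell}-\frac{p_{2\ell}}{q_{2\ell}}\Bigr|\le\frac2\ell<\frac1{Q_\ell Q_{2\ell}}\quad\text{for }\ell\ge\ell_0 .
\]
The two fractions must then coincide. The sequence $p_\ell/q_\ell$ is thus constant from $\ell_0$ on, and it converges to $\nu$. This proves the theorem with $q_0=Q_{\ell_0}$. \qed

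\begin{proof}[Proof of Corollary~\ref{cor:torus}]
For neutral local $O$, the spectral assumptions give $\omega_\Lambda(O^*[H^{(\Lambda)},O])\ge\gamma\,\omega_\Lambda(O^*(1-P_\Lambda)O)-o(1)$. The last assumption gives $\omega_\Lambda(O^*P_\Lambda O)=|\omega_\Lambda(O)|^2+o(1)$. Every limit point is therefore a gauge-invariant state satisfying (\ref{gap}).
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:entropy}}
\label{app:entropy}

\subsection{Reduction to a finite chain}
\label{sub:chain}

We first replace $H$ by a sum of positive terms which annihilate $\Omega$. The filter is Kitaev's \cite{Kitaev}, and the use of absolute values is from \cite{OAI}. We add a term which opens a gap in the charged sectors.

\begin{lem}
\label{lem:positive}
There are $g>0$ and an almost local family of neutral operators $0\le k_x\le1$ such that $k_x\Omega=0$ and, for all local $O$,
\[
\sum_x\omega(O^*k_xO)\ge g\bigl(\omega(O^*O)-|\omega(O)|^2\bigr).
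\]
\end{lem}

\begin{proof}
Let $v$ be a real Schwartz function whose Fourier transform equals $1$ at the origin and vanishes outside $(-\gamma,\gamma)$. For neutral $O$, put $\tilde O=\int v(t)\tau_t(O)dt-\omega(O)$, so that $\tilde O\Omega=0$. Define $k_x=c(|\tilde h_x|+\gamma|\tilde n_x|)$ with $c$ small. This family is almost local by (\ref{LR}) and the inequality $\||a|-|a'|\|\le\|a^2-a'^2\|^{1/2}$ for self-adjoint $a,a'$.

Since $\tau_t$ commutes with the derivations of $H$ and $N_{\ze^2}$, we have
\[
\sum_x\omega(O^*\tilde h_xO)=\omega(O^*[H,O]),\qquad
\sum_x\omega(O^*\tilde n_xO)=\omega(O^*[N_{\ze^2},O]).
\]
Both sides of the asserted inequality are additive over the components of $O$ of definite charge. Use $|\tilde h_x|\ge\tilde h_x$ and (\ref{gap}) for the neutral component, and $|\tilde n_x|\ge\pm\tilde n_x$ for the others. This gives the claim with $g=c\gamma$.
\end{proof}

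Fix $0<\varepsilon<1/4$. Let $n$ be large, $b=\lceil n^\varepsilon\rceil$, and let $X$ be a rectangle of size at most $n$. Put $\Lambda=X^{+2n}$ and $\cH=\cA_{\Lambda^{+2b}}\Omega$, a finite-dimensional space. For $x\in\Lambda^{+b}$ we replace $k_x$ by $\sk_x=\EE_{\cB_b(x)}k_x$, and for the other $x$ by $\EE_{\Lambda^c}k_x$. The norms of the changes sum to $O(n^{-\infty})$. The resulting quadratic form on $\cH$ defines an operator
\[
\sH=\sum_{x\in\Lambda^{+b}}\sk_x+\sH_\infty ,
\]
where $\sH_\infty\ge0$ commutes with $\cA_\Lambda$. By Lemma~\ref{lem:positive}, $\sH$ has a unique ground vector $\Psi=\Omega+O(n^{-\infty})$, with energy $E_0=O(n^{-\infty})$ and gap at least $g/2$. By uniqueness it defines an even state. Its entropies in $\Lambda$ differ from those of $\omega$ by $O(n^{-\infty})$. This is harmless in all estimates below, and we use the same symbol for both.

We call $\{x:\dist(x,X)=j\}$ the $j$-th \emph{layer}. Layer $0$ is $X$, and each of the layers $1,\ldots,2n$ has at most $Cn$ sites. Ordering the modes by layers gives a chain
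\[
\cH=\cH_0\otimes\cH_1\otimes\cdots\otimes\cH_{2n}\otimes\cH_\infty .
\]
An even operator on an interval of layers acts only on the corresponding factors, $\sH_\infty$ acts on $\cH_\infty$, and each Majorana monomial is a tensor product of unitaries. An operator $h$ on a ball of radius $\rho\ge1$ is a combination of at most $e^{C\rho^2}$ monomials, with coefficients bounded by $\|h\|$. Telescoping the conditional expectations gives
\begin{equation}
\label{shells}
\sk_x=\sum_{\rho=1}^bk_{x,\rho},\qquad k_{x,\rho}=k_{x,\rho}^*\in\cA_{\cB_\rho(x)},\qquad\|k_{x,\rho}\|=O(\rho^{-\infty}),
\end{equation}
with neutral terms. We write $\varphi_Q$ for the marginal of a vector $\varphi$ on $Q$.

\subsection{Flatness of the marginals}

This subsection and the next adapt \cite[Sec.~3]{OAI} to terms which cross several cuts.

\begin{lem}
\label{lem:conj}
Let $\varphi$ be a unit vector and $Q_1\subset\cdots\subset Q_m$ intervals of layers. Let $\sigma_j$ be invertible density matrices on $Q_j$ with $[\sigma_j,\varphi_{Q_j}]=0$ and $\varphi_{Q_j}\le2\sigma_j$. For $a_j\ge0$, put $\bar a=\sum_ja_j$ and $L(z)=\sigma_m^{za_m/2}\cdots\sigma_1^{za_1/2}$. If $h=h^*$ is supported in a ball of radius $\rho\ge1$, then $f(z)=\langle\varphi,L(z)hL(z)^{-1}\varphi\rangle$ satisfies
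\[
|f(z)|\le\|h\|\exp(C\rho^2\bar a|z|),\qquad f(-1)=\overline{f(1)}.
\]
\end{lem}

\begin{proof}
The second claim follows from $L(-1)^{-1}=L(1)^*$. For the first, regard the exponents $z_j=za_j/2$ as independent variables. If all are imaginary, $|f|\le\|h\|$.

Suppose that ${\rm Re}\,z_j=1/2$ and the others are imaginary. The factors with index below $j$ conjugate $h$ by a unitary on $Q_j$. For $l>j$, the unitary $\sigma_l^{-z_l}$ commutes with $\varphi_{Q_l}$, so it acts on $\varphi$ like a unitary on the complement of $Q_l$. These factors thus conjugate $h$ by a unitary on the complement of $Q_j$. Write $\varphi$ as a matrix $\Phi$ across this cut. Each monomial in $h$ contributes its coefficient times $\Tr(\Phi^*\sigma_j^{z_j}u\sigma_j^{-z_j}\Phi u')$, with unitaries $u,u'$. This trace is at most $\|\Phi^*\sigma_j^{1/2}\|_1\|\sigma_j^{-1/2}\Phi\|\le\sqrt2$ in modulus. Hence $|f|\le e^{C\rho^2}\|h\|$, and the same holds for ${\rm Re}\,z_j=-1/2$.

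By the three-lines theorem, the supremum of $\log|f|$ over the imaginary parts is convex in the real parts. This proves the bound when $\bar a|z|\le1$, with real parts in the convex hull of the points just considered.\footnote{The bound on $|f(z)|$ is asserted, and used below, only in this disk $\bar a|z|\le1$.}
\end{proof}

Let $0<\eta<1$ and $\Delta\ge2/\eta$. For a unit vector $\psi$ with entropy $S(Q)$ on $Q$, let $\Pi_Q$ be the spectral projection of $\psi_Q$ for $[e^{-S(Q)-\Delta},e^{-S(Q)+\Delta}]$. Its rank is at most $e^{S(Q)+\Delta}$. We call $\psi$ \emph{flat} on $Q$ if $\|(1-\Pi_Q)\psi\|\le\eta$. In that case, every projection $\pi$ on $Q$ satisfies
\begin{equation}
\label{lowrank}
\|\pi\psi\|\le\eta+e^{-\Delta/2}\le2\eta\quad\text{if }{\rm rank}\,\pi\le e^{S(Q)-2\Delta}.
\end{equation}

\begin{lem}
\label{lem:flat}
With $\Delta=C\sqrt n/\eta$, the vector $\Psi$ is flat on every interval $Q$ of layers in $[0,n]$.
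\end{lem}

\begin{proof}
Choose an invertible density matrix $\sigma$ which equals $\psi_Q$ or $\psi_Q/2$ on the support of $\psi_Q$, where $\psi=\Psi$. Put $R=\log\sigma$. The gap gives
\[
g\,{\rm Var}_\Psi(R)\le2\langle R\Psi,(\sH-E_0)R\Psi\rangle=-\langle\Psi,[R,[R,\sH]]\Psi\rangle .
\]
Terms outside $Q$ commute with $R$, and terms inside $Q$ do not contribute, by cyclicity of the trace. At most $Cn\rho$ balls of radius $\rho$ meet both $Q$ and its complement. By Lemma~\ref{lem:conj} and Cauchy's estimate, each corresponding term of (\ref{shells}) contributes at most $C\rho^4\|k_{x,\rho}\|$. Thus ${\rm Var}_\Psi(R)\le Cn$, and Chebyshev's inequality applies.
\end{proof}

\subsection{A bound below the volume}

For $1<\zeta<2$, consider the statement
\begin{equation}
\label{Szeta}
S(X)\le Cn^\zeta\quad\text{for all $n$ and all rectangles $X$ of size at most $n$.}
\end{equation}

\begin{prop}
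\label{prop:subvolume}
The bound {\rm(\ref{Szeta})} holds for some $\zeta<2$.
\end{prop}

\begin{proof}
Let $X$ be a square of large side $r$. Take $\varepsilon=1/5$ and $n=Mr$, with an integer $M$ to be fixed. For $1\le j\le n$, put $Q_j=X^{+j}$, $T_j=Q_j\setminus X$ and $a_j=a/(r+j)$. Here $a\le C/\log M$ is chosen so that $\sum_ja_j=2$. Let $d_j$ be the dimension of $\cH_0\otimes\cdots\otimes\cH_j$. For $m\le n$, let $\Phi_m$ be the maximum of
\[
\log\|L_m\cdots L_1\Psi\|^2+\sum_{j\le m}\frac{a_j}{d_j}\Tr\log(d_j\sigma_j),\qquad L_j=\sigma_j^{a_j/2},
\]
over density matrices $\sigma_j$ on $Q_j$. Each term of the sum is nonpositive, and the maximizers are invertible. Fix one, and let $\varphi$ be the normalization of $L\Psi$, where $L=L_m\cdots L_1$.

\emph{Stationarity.} We show by downward induction that $\sigma_j=(\varphi_{Q_j}+1/d_j)/2$. Assume this for the indices above $j$. By cyclicity, conjugation by $L_m\cdots L_{j+1}$ preserves the $\varphi$-expectation of operators on $Q_j$. A variation $\dot L_j$ therefore changes the first term by $2\,{\rm Re}\Tr(\varphi_{Q_j}\dot L_jL_j^{-1})$. Unitary conjugations of $\sigma_j$ show that $L_j^{-1}\varphi_{Q_j}L_j$ is self-adjoint, so $\sigma_j$ commutes with $\varphi_{Q_j}$. Varying the eigenvalues of $\sigma_j$ then gives the formula.

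\emph{Energy.} We have $\langle\varphi,L\sH L^{-1}\varphi\rangle=E_0$. For a term $k_{x,\rho}$, the factors $L_j$ with $Q_j$ disjoint from the ball cancel. Those with $Q_j$ containing the ball drop out by cyclicity. At most $2\rho$ factors remain. Their total weight $\bar a$ satisfies $\rho^2\bar a\le Cb^3/r\le1/2$. Lemma~\ref{lem:conj} and Cauchy's estimate on $|z|\le1/(\rho^2\bar a)$, applied to the even part of $f$, give
\[
|{\rm Re}f(1)-f(0)|\le C\rho^4\bar a^2\|k_{x,\rho}\|.
\]
Now $\bar a^2\le2\rho\sum a_j^2$, the sum being over the remaining indices, and at most $C\rho^2(r+j)$ balls cross the boundary of $Q_j$. Hence
\[
\langle\varphi,\sH\varphi\rangle-E_0\le C\sum_j(r+j)a_j^2\le C/\log M
\]
with $C$ independent of $M$. We fix $M$ so large that $\|\varphi-\Psi\|\le1/10$ after a choice of phase.

\emph{Upper bound.} Use Lemma~\ref{lem:flat} with $\eta=1/(100n)$, so that $\Delta\le Cr^{3/2}$. Let $\pi$ project onto the eigenvalues of $\sigma_m$ above $e^{-S(Q_m)+2\Delta}$. By (\ref{lowrank}), $\|\pi\varphi\|\le1/2$. Therefore
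\[
\|L\Psi\|\le2\|(1-\pi)L_m\|\,\|L_{m-1}\cdots L_1\Psi\|,
\]
and so $\Phi_m\le\Phi_{m-1}-a_m(S(Q_m)-2\Delta)+\log4$. Summing over $m$,
\[
\Phi_n\le-\sum_ja_jS(Q_j)+Cr^{3/2}.
\]

\emph{Lower bound.} For a unit vector $u\in\cH_0$, try
\[
\sigma_j=\tfrac12\bigl(|u\rangle\langle u|\otimes\Pi_{T_j}/\Tr\Pi_{T_j}+1/d_j\bigr).
\]
On the range of $|u\rangle\langle u|$ we have $L_j=c_jC_j$, where $c_j^2\ge(\frac12e^{-S(T_j)-\Delta})^{a_j}$ and $\Pi_{T_j}\le C_j\le1$. The operator $C_j$ acts on $T_j$ and is independent of $u$. By flatness, $\|\Pi_XC_n\cdots C_1\Psi\|\ge1/2$. Some $u$ in the range of $\Pi_X$ thus satisfies $\|\langle u|C_n\cdots C_1\Psi\|^2\ge\frac14e^{-S(X)-\Delta}$. Since $d_j\sigma_j\ge1/2$,
\[
\Phi_n\ge-S(X)-\sum_ja_jS(T_j)-Cr^{3/2}.
\]

The two bounds and strong subadditivity give $S(X|T_n)\le\frac12S(X)+Cr^{3/2}$. Let $s(r)$ be the supremum of the entropy over squares of side $r$, and put $M'=2M+1$. Since $T_n$ consists of $M'^2-1$ such squares,
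\[
s(M'r)\le(M'^2-\tfrac12)s(r)+Cr^{3/2}.
\]
Hence $s(r)\le Cr^\zeta$ along the powers of $M'$, for some $\zeta\in(3/2,2)$. Expanding the sides of a rectangle of size at most $n$ in base $M'$ divides it into squares, with at most $Cn/r$ of each side $r=M'^k\le n$. Subadditivity gives (\ref{Szeta}).
\end{proof}

\subsection{Information across a collar}

We use $e^{-t\sH}$ as an approximate ground-state projection, in the spirit of \cite{AKLV}. The next proposition shows that it almost factorizes across zones of width $w$, even for times $t$ much longer than $w$. The proof is in Appendix~\ref{app:fact}.

\begin{prop}
\label{prop:fact}
Let $I_1<\cdots<I_{2M}$ be disjoint intervals of $6w+1$ layers in $[1,n]$, and let $1\le t\le w^2/b^{12}$. For large $n$, $e^{-t\sH}$ is a limit of finite sums
\begin{equation}
\label{fact}
\mathsf O=\sum_{i_1,\ldots,i_{2M}}\ \prod_{f=1}^{2M}c_f(i_f)\;(O_1O_3\cdots O_{2M-1})(O_0O_2\cdots O_{2M}).
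\end{equation}
Here $O_j$ is a contraction on the factors from $\min I_j$ to $\max I_{j+1}$, and it depends only on $i_j$ and $i_{j+1}$. The operators $O_0$ and $O_{2M}$ extend to the ends of the chain and depend on one label each. The weights are nonnegative, and
\[
\sum_{i}c_f(i)\le e^\kappa,\qquad\kappa=C\bigl(1+b^{19}nt^2/w^3\bigr).
\]
\end{prop}

Consider any finite chain, divided into consecutive intervals $Z_0,Y_1,Z_1,\ldots,Y_M,Z_M$. Let $P_1\subset\cdots\subset P_{2M}$ be the parts to the left of the $2M$ cuts. Attach an arbitrary finite-dimensional bond space $\mathcal E_f$ to each cut, with $\mathcal E_0=\mathcal E_{2M+1}=\mathbb C$. We define $\cost_Y(\xi)$ as the infimum of $\prod_l\|V_l\|\prod_l\|\varphi_l\|$ over all representations
\begin{gather*}
\xi=(V_1\otimes\cdots\otimes V_M)(\varphi_0\otimes\cdots\otimes\varphi_M),\\
\varphi_l\in\mathcal E_{2l}\otimes\cH_{Z_l}\otimes\mathcal E_{2l+1},\qquad V_l:\mathcal E_{2l-1}\otimes\mathcal E_{2l}\to\cH_{Y_l}.
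\end{gather*}
For a unit vector $\psi$, put $\cJ_Y(\psi)=\sum_fS(P_f)-\sum_lS(Y_l)$. This is the sum over $l$ of the mutual information between the two sides of $Y_l$.

\begin{lem}
\label{lem:cost}
Let $\psi$ be flat on all $P_f$ and $Y_l$, with $\eta=1/(100M)$.
\begin{enumerate}
\item[(a)] Some $\tilde\psi$ with $\|\tilde\psi-\psi\|\le0.03$ has $\cost_Y(\tilde\psi)\le e^{\cJ_Y(\psi)/2+2M\Delta}$.
\item[(b)] Every $\xi$ with $\|\xi-\psi\|\le1/4$ has $\cost_Y(\xi)\ge\frac12e^{\cJ_Y(\psi)/2-3M\Delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $D_f$ be the diagonal matrix of nonzero Schmidt coefficients at the cut $f$. Let $\Theta_j$ be $\psi$ expressed in the Schmidt bases of the parts to the left and right of the $j$-th interval. It is a unit vector with the same marginal on that interval as $\psi$. The canonical matrix product form reads
\[
\psi=\Theta_0D_1^{-1}\Theta_1D_2^{-1}\cdots D_{2M}^{-1}\Theta_{2M}.
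\]
Put $\tilde\psi=(\prod_l\Pi_{Y_l})\Pi_{P_1}\cdots\Pi_{P_{2M}}\psi$, which is within $3M\eta$ of $\psi$. In this order, each $\Pi_{P_f}$ truncates $D_f^{-1}$ to a matrix of norm at most $e^{(S(P_f)+\Delta)/2}$. As a map from the two bonds to $Y_l$, the tensor $\Pi_{Y_l}\Theta_{2l-1}$ has norm at most $e^{(-S(Y_l)+\Delta)/2}$. Let $V_l$ be this map composed with the two adjacent truncated matrices, and let $\varphi_l=\Theta_{2l}$.

(b) Given a representation of $\xi$, replace $V_l$ by $\Pi_{Y_l}V_l$, whose Hilbert--Schmidt norm is at most $e^{(S(Y_l)+\Delta)/2}\|V_l\|$. Call the resulting tensors $T_0,\ldots,T_{2M}$, and put $R_f=e^{S(P_f)-2\Delta}$. We contract them from the left. Regard $G_1=T_0$ as a matrix from the first bond to $P_1$. Given $G_f$, let $\pi_f$ project onto its left singular vectors with singular value above $\|G_f\|_2/\sqrt{R_f}$. The rank of $\pi_f$ is at most $R_f$. Let $G_{f+1}$ be the contraction of $(1-\pi_f)G_f$ with $T_f$. Then $\|G_{f+1}\|_2\le\|G_f\|_2\|T_f\|_2/\sqrt{R_f}$. Hence
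\[
\Bigl\|(1-\pi_{2M})\cdots(1-\pi_1)\prod_l\Pi_{Y_l}\,\xi\Bigr\|\le\prod_j\|T_j\|_2\prod_fR_f^{-1/2}.
\]
By flatness and (\ref{lowrank}), the left-hand side is at least $3/4-5M\eta\ge1/2$.
\end{proof}

In Proposition~\ref{prop:fact}, let $Y_l$ be the interval between $I_{2l-1}$ and $I_{2l}$, and put $Y_l'=I_{2l-1}\cup Y_l\cup I_{2l}$. Then
\begin{equation}
\label{widen}
\cost_{Y'}(\mathsf O\xi)\le e^{2M\kappa}\cost_Y(\xi).
\end{equation}
Indeed, add the factors of $I_f$ and a register for $i_f$ to the bond $\mathcal E_f$, and use
\begin{align*}
\varphi_l'&=\sum\sqrt{c_{2l}c_{2l+1}}\;|i_{2l},i_{2l+1}\rangle\otimes O_{2l}\varphi_l,\\
V_l'&=\sum\sqrt{c_{2l-1}c_{2l}}\;\langle i_{2l-1},i_{2l}|\otimes O_{2l-1}V_l .
\end{align*}
Each label enlarges two of the norms, each by a factor of at most $e^{\kappa/2}$.

\begin{prop}
\label{prop:collar}
Assume {\rm(\ref{Szeta})}, and put $\beta=(2-\zeta)/14$. Then $\mu(X,n^{1-\beta})\le Cn^{\zeta-\beta}$ for all rectangles $X$ of size at most $n$.
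\end{prop}

\begin{proof}
Take $\varepsilon=\beta/19$, $M=\lceil n^\beta\rceil$, $w=\lceil n^{1-4\beta}\rceil$ and $\eta=1/(100M)$. Let $t=C_1n^\zeta$ with a large constant $C_1$. For large $n$ we then have
\[
t\le w^2/b^{12},\qquad20M^2w\le n^{1-\beta},\qquad\kappa+\Delta\le Cn^{\zeta-\beta}.
\]
Divide the layers $1,\ldots,20M^2w$ into $M$ equal bands. In each band, start from a middle layer and enlarge it $M$ times by $6w+1$ layers on both sides. The mutual information between the two sides of the interval decreases at each step, and is initially at most $Cn^\zeta$. At some step it therefore decreases by at most $Cn^\zeta/M$. Let $Y_l\subset Y_l'$ be such a step in the $l$-th band. This determines the intervals $I_f$, and
\begin{equation}
\label{pigeon}
\cJ_Y(\Psi)-\cJ_{Y'}(\Psi)\le Cn^\zeta .
\end{equation}

As in \cite{OAI}, we next swap the entanglement of $X$ with that of an auxiliary pair. Add copies $\cH_{\rm L}$ and $\cH_{\rm R}$ of $\cH_0$ at the left and right ends of the chain. Let $\Psi'\in\cH_1\otimes\cdots\otimes\cH_\infty\otimes\cH_{\rm R}$ be $\Psi$ with its factor $\cH_0$ moved to $\cH_{\rm R}$. Write $S=S(X)$. With $P_f$ the left parts for the division $Y$ of the original chain,
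\begin{equation}
\label{swapgain}
2MS+\cJ_Y(\Psi)-\cJ_Y(\Psi')=\sum_f\bigl[S+S(X|P_f\setminus X)\bigr]\ge2M\mu(X,n^{1-\beta}).
\end{equation}
By Lemma~\ref{lem:flat}, we may apply Lemma~\ref{lem:cost}(a) to $\Psi'$. Let $\tilde\Psi'$ be the resulting vector, and $\tilde\Psi$ the same vector with $\cH_{\rm R}$ moved back. The matrix $\chi=\Tr_{X^c}|\tilde\Psi\rangle\langle\Psi|$ satisfies $\|\chi-\Psi_X\|_1\le0.03$ and
\[
(|\Psi\rangle\langle\Psi|\otimes1)(u\otimes\tilde\Psi')=\Psi\otimes\chi u\qquad(u\in\cH_0).
\]
Let $\chi u_a=s_av_a$, $a=1,\ldots,R$, list its singular values $s_a\ge e^{-S-2\Delta}$ with their singular vectors. The smaller singular values contribute at most $e^{-\Delta}$ to $\Tr\Pi_X\chi$. The listed ones contribute at most $0.03+Re^{-S+\Delta}$. Since $|\Tr\Pi_X\chi|\ge0.96$, we find $R\ge\frac12e^{S-\Delta}$. Define
\[
\xi=R^{-1/2}\sum_as_a^{-1}|a\rangle_{\rm L}\otimes u_a\otimes\tilde\Psi',\qquad
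\Xi=R^{-1/2}\sum_a|a\rangle_{\rm L}\otimes\Psi\otimes v_a .
\]
The ground-state projection maps $\xi$ to $\Xi$. Moreover,
\[
\|\xi\|\le2e^{S+2\Delta},\qquad\cost_Y(\xi)\le e^{S+2\Delta}\cost_Y(\tilde\Psi').
\]
If $C_1$ is large, the gap and Proposition~\ref{prop:fact} give an operator (\ref{fact}) with $\|e^{tE_0}\mathsf O\xi-\Xi\|\le1/4$. Here $tE_0\le1$. The vector $\Xi$ is flat on the required intervals, and $\cJ_{Y'}(\Xi)=\cJ_{Y'}(\Psi)+2M\log R$. Lemma~\ref{lem:cost} and (\ref{widen}) now yield
\[
\cJ_{Y'}(\Psi)+2MS\le\cJ_Y(\Psi')+2S+CM(\Delta+\kappa).
\]
Together with (\ref{pigeon}) and (\ref{swapgain}), this gives $\mu(X,n^{1-\beta})\le C(n^\zeta/M+\Delta+\kappa)$.
\end{proof}

This bound improves its own hypothesis. The collar $T$ of width $m=\lfloor n^{1-\beta}\rfloor$ is a union of at most $Cn/m$ rectangles of size at most $m$. Hence
\[
S(X)\le\mu(X,m)+S(T)\le Cn^{\zeta-\beta(\zeta-1)}.
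\]
The iterates of $\zeta\mapsto\zeta-(2-\zeta)(\zeta-1)/14$ decrease to $1$. Starting from Proposition~\ref{prop:subvolume}, we obtain (\ref{Szeta}) with $\zeta=31/30$ in finitely many steps. One more application of Proposition~\ref{prop:collar} gives
\begin{equation}
\label{weak}
\mu(X,n^\alpha)\le Cn^\alpha\quad\text{for all $n$ and all rectangles of size at most $n$,}
\end{equation}
with $\alpha=0.97$.

\subsection{Amplification}

We call $\alpha\in(0,1)$ \emph{admissible} if Theorem~\ref{thm:entropy}(a) holds for it. The next statement is analogous to the amplification step of \cite{OAI}; we prove it with two copies and a Gaussian filter.

\begin{prop}
\label{prop:amplify}
If {\rm(\ref{weak})} holds for some $\alpha\in(0,1)$, then every $\alpha'\in(\alpha,1)$ is admissible.
\end{prop}

\begin{proof}
Take $\varepsilon=(\alpha'-\alpha)/5$, $m=\lfloor n^{\alpha'}\rfloor$ and $u=n^{\alpha+\varepsilon}$. Divide the chain into the layers $P=[0,m/3]$, the layers $T=(m/3,2m/3]$, and the rest $Y$. By (\ref{weak}), $I:=I(P:Y)\le Cn^\alpha$. On two copies of the chain, write $\Psi_2=\Psi\otimes\Psi$, and let $\sS_P$ exchange the copies of $P$.

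Put $\rho=\Psi_{PY}$, and let $s_1\ge s_2\ge\cdots$ be the operator Schmidt coefficients of $\rho^{1/2}$. Then $s_1\ge\Tr\rho^{1/2}(\Psi_P\otimes\Psi_Y)^{1/2}\ge e^{-I/2}$, by Jensen's inequality. Expanding in self-adjoint Schmidt bases gives
\[
\Tr\bigl[(\rho\otimes\rho)^{1/2}\sS_P(\rho\otimes\rho)^{1/2}\sS_P\bigr]=\sum_as_a^4\ge e^{-2I}.
\]
By Uhlmann's theorem there is a unitary $V$ on the two copies of $T$ such that $O=V\sS_P$ satisfies $\lambda:=\langle\Psi_2,O\Psi_2\rangle\ge e^{-2I}$.

Evolve $O$ under $\sH\otimes1+1\otimes\sH$, and let $\tilde O$ be its average over a centered Gaussian time of variance $u$. By the gap, both $\tilde O\Psi_2$ and $\tilde O^*\Psi_2$ equal $\lambda\Psi_2$ up to $Ce^{-cu}$. Times $|t|>u$ also contribute at most $Ce^{-cu}$.

The operator $O$ commutes with $\sk_x\otimes1+1\otimes\sk_x$ unless $\cB_b(x)$ meets $T$. Since $b^3u=o(m)$, Duhamel's formula and (\ref{LR0}) allow us, for $|t|\le u$, to keep only the terms supported in the layers $1,\ldots,m$. The error is again at most $Ce^{-cu}$. Thus $\tilde O$ equals $\lambda B\sS_X$ up to such an error, where $B$ acts on the two copies of these layers and $\|B\|\le1/\lambda$. As $I=o(u)$,
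\[
B\Psi_2\approx\sS_X\Psi_2,\qquad B^*\sS_X\Psi_2\approx\Psi_2,
\]
with errors at most $Ce^{-cu}$. For any contraction $Z$ on the first copy which acts trivially on the layers $1,\ldots,m$, it follows that
\[
\langle\sS_X\Psi_2,Z\sS_X\Psi_2\rangle\approx\langle\Psi_2,ZB^*\sS_X\Psi_2\rangle\approx\langle\Psi_2,Z\Psi_2\rangle .
\]
The left-hand side is the expectation in the product of the marginals of $\Psi$ on $X$ and beyond layer $m$. Their joint marginal is therefore within $Ce^{-cu}$ of this product in trace norm. Their mutual information is $\mu(X,m)$, and continuity of the entropy finishes the proof.
\end{proof}

\subsection{Thin collars and corners}

Let $\alpha$ be admissible, $\ell$ a large power of two, and $m$ the smallest power of two with $m\ge\ell^\alpha$. Then $8m$ divides $\ell$, and $\mu(X,m)\le1$ for rectangles of size at most $\ell$.

\begin{lem}
\label{lem:frame}
Let $A$ be a rectangle whose sides are multiples of $m$ between $8m$ and $\ell$. Distribute the four sides and four corners of the frame $A^{+m}\setminus A$ between $B$ and $B'$. Then $\Sigma(A;B,B')\le9+32\,\delta(m)$.
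\end{lem}

\begin{proof}
Tile $A$ by cells of side $m$. The core is obtained by removing two rows of cells along each side. Along each side, take these two rows and omit three cells at both ends; we call the results the outer and inner strips. There remain $32$ cells near the corners. We order the pieces in three groups:
\begin{enumerate}
\item the core, and the outer strips along the sides facing $B'$;
\item the $32$ single cells;
\item the inner strips along the sides facing $B'$, and the union of the two strips along each side facing $B$.
\end{enumerate}
Now apply (\ref{chain}). Every cell adjacent to a piece of the first group comes later or lies in $B'$. Every cell adjacent to a piece of the third group comes earlier or lies in $B$. Each of these at most nine rectangles $A_i$ thus contributes at most $\mu(A_i,m)\le1$. Each single cell contributes at most $\delta(m)$.
\end{proof}

In particular, $\delta(2^k)\le9+32\,\delta(2^{\lceil\alpha k\rceil})$ for large $k$. For small $k$ we use the volume bound. By induction,
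\begin{equation}
\label{polylog}
\delta(\ell)\le C(\log\ell)^p\quad\text{whenever }32\,\alpha^p<1 .
\end{equation}

Let $X$ have size at most $n$, and choose $\ell$ within a factor two of $n^{2/(2+\alpha)}$. Let $\hat X$ be the union of the squares of the $8m$-grid which meet $X$. The $\ell$-grid divides $\hat X$ into at most $C(n/\ell)^2$ rectangles. In any order, Lemma~\ref{lem:frame} applies to each term of the chain rule for $\mu(\hat X,m)$. Also, $\hat X^{+m}\subset X^{+9m}$, so (\ref{chain}) and the positivity and monotonicity of $\Sigma$ give $\mu(X,9m)\le\mu(\hat X,m)$. Therefore
\[
\mu(X,9m)\le Cn^{2\alpha/(2+\alpha)}(\log n)^p,\qquad 9m\le Cn^{2\alpha/(2+\alpha)}.
\]
Thus (\ref{weak}) holds for every exponent above $2\alpha/(2+\alpha)$. By Proposition~\ref{prop:amplify}, all such exponents below $1$ are admissible.

The exponent $0.98$ is admissible by (\ref{weak}) and Proposition~\ref{prop:amplify}. The infimum $\alpha_*$ of the admissible exponents satisfies $\alpha_*\le2\alpha_*/(2+\alpha_*)$, and hence is zero. This proves part (a) of Theorem~\ref{thm:entropy}. Part (b) follows from (\ref{polylog}) by taking $\alpha$ small. \qed

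\section{Proof of Proposition~\ref{prop:fact}}
\label{app:fact}

We write $e^{-t\sH}$ as an average of products of contractions, each of which is close to the identity along a moving front in every $I_f$. Near a front, the gates can then be replaced by sparse random ones, and a cut can be drawn around almost all of them.

\subsection{Moving fronts}

Put $\ell=b^4$ and $p=\lfloor w/4\ell\rfloor$. Divide the time into $p$ epochs of length $t_0=t/p\le8\ell t/w$, and each epoch into steps of a small length $\tau$. As $\tau\to0$,
\begin{equation}
\label{trotter}
\Bigl[e^{-\tau\sH_\infty}\prod_x(1-\tau\sk_x)\Bigr]^{t/\tau}\longrightarrow e^{-t\sH}.
\end{equation}
We show that the left-hand side has the form (\ref{fact}).

Let $m_f$ be the middle layer of $I_f$, and write $r(x)=\dist(x,X)$. For $\theta_f\in[0,1)$, the $f$-th front in the epoch $s=1,\ldots,p$ is placed at
\[
r_{f,s}=m_f+\theta_fw+(-1)^f4\ell s\in[m_f-w,m_f+2w].
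\]
If $r(x)\in I_f$, we replace each gate $1-\tau\sk_x$ of this epoch by
\[
1-\tau z\sk_x,\qquad z=1-e^{2\pi i(r_{f,s}-r(x))/w}.
\]
This is a contraction, because $0\le\tau\sk_x\le1$ and $|1-z|=1$. The new product is a polynomial in the variables $e^{2\pi i\theta_f}$, and its constant term is the left-hand side of (\ref{trotter}). We recover that term by averaging the variables independently over roots of unity of sufficiently high order.

\subsection{Sparse gates}

We call a gate \emph{weak} if $|r(x)-r_{f,s}|\le\ell$. There are at most $Cn\ell$ weak gates per front and step, and they satisfy $|z|\le z_0:=2\pi\ell/w$. Put $\lambda=1/(t_0b^3)$. Then $z_0/\lambda\le Cb^{11}t/w^2\le1$. For a weak gate we write
\[
1-\tau z\sk_x=(1-\tau\lambda)\cdot1+\tau\lambda a\cdot\frac{1-z\sk_x/\lambda}{a},\qquad a=\sqrt{1+z_0^2/\lambda^2}.
\]
The fraction is a contraction, since ${\rm Re}\,z\ge0$. We expand all weak gates in this way, calling a gate \emph{active} when the second term is chosen and discarding it otherwise. The two weights sum to at most $\exp(\tau z_0^2/2\lambda)$. The total weight for one front is therefore at most
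\begin{equation}
\label{weight}
\exp\bigl(Cn\ell tz_0^2/\lambda\bigr)\le\exp\bigl(Cb^{19}nt^2/w^3\bigr).
\end{equation}
With the weights normalized, the gates are active independently, each with probability at most $2\tau\lambda$.

\subsection{Choosing the cuts}

Fix a front and an epoch. Join two active gates if their balls intersect, regardless of their times. A \emph{crossing} is a path which starts at a ball meeting the layers $\le r_{f,s}-\ell+b$ and ends at a ball meeting the layers $\ge r_{f,s}+\ell-b$. It has at least $L=b^3-2$ vertices.

The expected number of active gates at one site is at most $2/b^3$, and a ball meets at most $25b^2$ balls. The expected number of self-avoiding paths with $L$ vertices is thus at most $\epsilon=Cn\ell(50/b)^{L-1}$. Let $J$ be the largest number of vertex-disjoint crossings. Independence and the union bound give ${\rm Prob}(J\ge j)\le\epsilon^j$.

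By Menger's theorem we can choose $J$ \emph{exceptional} gates which meet all crossings. Remove them from the graph. Let $R_{f,s}$ consist of the layers $\le r_{f,s}-\ell+b$, together with the balls of all remaining components which meet those layers. It does not meet the layers $\ge r_{f,s}+\ell-b$. Every nonexceptional gate of the epoch, weak or not, is supported either inside $R_{f,s}$ or outside it.

Expand each exceptional gate into at most $D=e^{Cb^2}$ even Majorana monomials, with coefficients of modulus at most one. Absorbing the phase of the coefficient, write each monomial as $M'M''$, with $M'$ inside $R_{f,s}$ and $M''$ outside. This multiplies the weight by at most $D^J$. For large $n$ we have $D\epsilon\le e^{-b}$, so the expectation of $D^J$ is at most $1+2e^{-b}$. The $p\le n$ independent epochs thus enlarge (\ref{weight}) by a factor of at most $2$.

The label $i_f$ records $\theta_f$, the active gates and the chosen monomials at the front $f$. The weights are products over the fronts.

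\subsection{Reordering}

To make all factors even, insert an auxiliary empty mode into the layer $m_f$, with a Majorana operator $\xi_f$. If $M'$ and $M''$ are odd, replace them by $M'\xi_f$ and $\xi_fM''$. Their product is unchanged.

Apart from these modes, each factor in the epoch $s$ is now supported in one of the \emph{domains} $R_{j+1,s}\setminus R_{j,s}$, $0\le j\le2M$. Here $R_{0,s}$ is empty, $R_{2M+1,s}$ is the whole system, and $e^{-\tau\sH_\infty}$ belongs to the last domain. Let $O_j$ be the ordered product, over all epochs, of the factors in the $j$-th domain. It is a contraction with the required support, and it depends only on $i_j$ and $i_{j+1}$.

Each front moves by $4\ell$ per epoch, while the boundary of $R_{f,s}$ stays within $\ell$ of the front. Hence the domains with odd $j$ grow, and those with even $j$ shrink. A factor in an even domain is therefore disjoint from all factors in odd domains of the same or an earlier epoch, and we can move it to their right. Different domains of the same parity are disjoint at all times. In these exchanges two factors commute unless both contain the same $\xi_f$, in which case they anticommute. The total sign is thus a product of signs each depending on a single $i_f$, and we absorb them into the $O_f$. This gives the ordering in (\ref{fact}).

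Finally, compress to the empty auxiliary modes, and insert a basis of each mode between the two brackets in (\ref{fact}). This adds one bit to each label and doubles its total weight. The bound on $\kappa$ now follows from (\ref{weight}). \qed

\begin{thebibliography}{99}

\bibitem{AKLV} Arad, I., Kitaev, A., Landau, Z., Vazirani, U.: An area law and sub-exponential algorithm for 1D systems. arXiv:1301.1162.

\bibitem{BBDFanyon} Bachmann, S., Bols, A., De Roeck, W., Fraas, M.: Many-body Fredholm index for ground-state spaces and Abelian anyons. Phys. Rev. B {\bf 101} (2020), 085138.

\bibitem{BBDF} Bachmann, S., Bols, A., De Roeck, W., Fraas, M.: Rational indices for quantum ground state sectors. J. Math. Phys. {\bf 62} (2021), 011901. arXiv:2001.06458.

\bibitem{BCFO} Bachmann, S., Corbelli, M., Fraas, M., Ogata, Y.: Tensor category describing anyons in the quantum Hall effect and quantization of conductance. arXiv:2410.04736.

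\bibitem{Drouot} Drouot, A.: Fractional Hall conductance in quantum spin systems. arXiv:2612.10740.

\bibitem{HM} Hastings, M. B., Michalakis, S.: Quantization of Hall conductance for interacting electrons on a torus. Commun. Math. Phys. {\bf 334} (2015), 433--471.

\bibitem{KS} Kapustin, A., Sopenko, N.: Hall conductance and the statistics of flux insertions in gapped interacting lattice systems. J. Math. Phys. {\bf 61} (2020), 101901. arXiv:2006.14151.

\bibitem{KLLRS} Kim, I. H., Levin, M., Lin, T.-C., Ranard, D., Shi, B.: Universal lower bound on topological entanglement entropy. Phys. Rev. Lett. {\bf 131} (2023), 166601.

\bibitem{Kitaev} Kitaev, A.: Anyons in an exactly solved model and beyond. Ann. Phys. {\bf 321} (2006), 2--111.

\bibitem{KDP} von Klitzing, K., Dorda, G., Pepper, M.: New method for high-accuracy determination of the fine-structure constant based on quantized Hall resistance. Phys. Rev. Lett. {\bf 45} (1980), 494--497.

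\bibitem{Koma} Koma, T.: Topological current in fractional Chern insulators. arXiv:1504.01243.

\bibitem{Laughlin} Laughlin, R. B.: Quantized Hall conductivity in two dimensions. Phys. Rev. B {\bf 23} (1981), 5632--5633.

\bibitem{Levin} Levin, M.: Physical proof of the topological entanglement entropy inequality. arXiv:2408.04592.

\bibitem{LiebRobinson} Lieb, E. H., Robinson, D. W.: The finite group velocity of quantum spin systems. Commun. Math. Phys. {\bf 28} (1972), 251--257.

\bibitem{LiebRuskai} Lieb, E. H., Ruskai, M. B.: Proof of the strong subadditivity of quantum-mechanical entropy. J. Math. Phys. {\bf 14} (1973), 1938--1941.

\bibitem{NSY} Nachtergaele, B., Sims, R., Young, A.: Lieb-Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems. arXiv:1705.08553.

\bibitem{NTW} Niu, Q., Thouless, D. J., Wu, Y. S.: Quantized Hall conductance as a topological invariant. Phys. Rev. B {\bf 31} (1985), 3372--3377.

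\bibitem{OAI} OpenAI: A two-dimensional area law from a global spectral gap. Preprint dated September 24, 2026, github.com/openai/math.

\bibitem{TW} Teufel, S., Wessel, T.: Lieb-Robinson bounds, automorphic equivalence and LPPL for long-range interacting fermions. arXiv:2507.03319.

\bibitem{TKNN} Thouless, D. J., Kohmoto, M., Nightingale, M. P., den Nijs, M.: Quantized Hall conductance in a two-dimensional periodic potential. Phys. Rev. Lett. {\bf 49} (1982), 405--408.

\bibitem{TSG} Tsui, D. C., Stormer, H. L., Gossard, A. C.: Two-dimensional magnetotransport in the extreme quantum limit. Phys. Rev. Lett. {\bf 48} (1982), 1559--1562.

\bibitem{Winter} Winter, A.: Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints. Commun. Math. Phys. {\bf 347} (2016), 291--313.

\end{thebibliography}
\end{document}
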